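# Free Burnside groups of large odd exponent have Assouad–Nagata dimension two

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the free Burnside group $\mathbf B(m,n)$ has asymptotic dimension and Assouad–Nagata dimension equal to $2$, for all $m\ge2$ and all sufficiently large odd $n$. In particular, infinite finitely generated torsion groups can have finite asymptotic dimension, and these Burnside groups are exact. The main tool is a metric theorem: a complete geodesic space that is close enough to a cactus at every location and scale has Assouad–Nagata dimension at most $2$. The method also gives Tarski monsters of finite Assouad–Nagata dimension.

## 1. Introduction

A central problem of large-scale dimension theory is to decide which finitely generated groups have finite asymptotic dimension $\operatorname{asdim}$ [Gr], and which have finite Assouad–Nagata dimension $\dim_{AN}$, its linearly controlled version. Following Nowak [No], Brodskiy, Dydak and Lang [BDL] settled the second question for wreath products $H\wr G$ with $H\neq1$ finite: $\dim_{AN}(H\wr G)$ is finite exactly when $G$ has at most linear growth.

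We answer both questions for the free Burnside groups
$$\mathbf B(m,n)=F_m/\langle\!\langle w^n:w\in F_m\rangle\!\rangle$$
of large odd exponent. These groups are infinite by the Novikov–Adian theorem [Ad].

### Previous results

Hyperbolic groups have finite asymptotic dimension [Gr, Ro]. For infinite presentations, the closest result is due to Sledd [Sl]: finitely generated $C'(1/6)$ groups have $\dim_{AN}\le2$. It does not apply to Burnside groups, whose relators contain large parts of shorter relators, nested to arbitrary depth.

For torsion groups, the known results pointed the other way. The first Grigorchuk group has infinite asymptotic dimension [Sm]. Coulon and Gruber [CG] constructed finitely generated groups of finite exponent that coarsely contain expanders, and hence are not exact.

Free Burnside groups of large odd exponent are known to be $C^*$-simple [OO], to be $C^*$-selfless [Ca], and to have cost one [DES]. To my knowledge, it was not known whether they are exact, or whether any infinite finitely generated torsion group has finite asymptotic dimension.

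### New results

**Theorem A.** *There is $n_0$ such that, for all integers $m\ge2$ and all odd $n\ge n_0$,*
$$\operatorname{asdim}\mathbf B(m,n)=\dim_{AN}\mathbf B(m,n)=2.$$

Consequently these groups have Yu's property A [HR], their reduced $C^*$-algebras are exact [Oz], and they satisfy the coarse Baum–Connes conjecture [Yu]. They embed coarsely in Hilbert space, with compression exponent $1$ [Ga]. Combining Theorem A with [BDL] also shows that $(\mathbb Z/2)\wr\mathbf B(m,n)$ is a finitely generated group of finite exponent with $\operatorname{asdim}=2$ and $\dim_{AN}=\infty$.

The upper bound comes from a theorem about metric spaces. A *theta* is a union of three rectifiable arcs that have the same two distinct endpoints and are otherwise disjoint. A *cactus* is a geodesic space containing no theta. A sequence $(X_k,d_k)$ of complete geodesic spaces is a *cactus sequence* if
$$\lim\nolimits_\omega (X_k,d_k/s_k,x_k)$$
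is a cactus for every nonprincipal ultrafilter $\omega$, all base points $x_k$, and all scales $s_k>0$.

**Theorem B.** *If $(X_k)$ is a cactus sequence, then $\dim_{AN}X_k\le2$ for all sufficiently large $k$.*

**Theorem C.** *A finitely generated group all of whose asymptotic cones are cacti has finite Assouad–Nagata dimension.*

Olshanskii, Osin and Sapir proved that every asymptotic cone of a graded small cancellation group is tree-graded with respect to circles [OOS, Theorem 4.17]. Such a space is a cactus, so Theorem C applies to all these groups. They include Tarski monsters: nonabelian groups whose nontrivial proper subgroups are all infinite cyclic [OOS, Theorem 4.26].

### Method

For fixed $n$, the asymptotic cones of $\mathbf B(m,n)$ have no cut points [DS]. We therefore let the exponent vary. Section 5 shows that the Cayley graphs form a cactus sequence as $n\to\infty$ through odd integers. Because of this compactness step, we give no explicit value of $n_0$.

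To prove Theorem B we push spheres towards a base point, as in [Ro, BF, Sl]. At each scale, a small set either contracts or is collapsed to two points. This fails only near *forks*, where almost shortest paths to the base point diverge for a long time. Forks turn out to be sparse. Small forks can then be absorbed, and large ones are avoided by changing the base point.

The treatment of sparse sets is inspired by Gács's technique of islands; see [DRS]. Lemma 2.1 and Lemma 4.5 adapt the standard union and Hurewicz arguments [BD, BDLM]. The lower bound, in Section 6, uses asphericity and an $\ell^2$-dimension count.

## 2. Conventions

We write $B(x,r)$ for the closed ball. An *$s$-path* is a finite sequence with consecutive distances at most $s$. The *$s$-components* of a set are the classes of points joined by $s$-paths in that set.

A *$(q,s,D)$-colouring* is a partition into $q$ possibly empty sets whose $s$-components have diameter at most $D$. We have $\operatorname{asdim}Z\le d$ if for every $s>0$ the space $Z$ has a $(d+1,s,D)$-colouring for some $D$. We have $\dim_{AN}Z\le d$ if one can take $D=Cs$. Equivalently, for every $s$ there is a cover by sets of diameter at most $C's$ such that each set of diameter at most $s$ meets at most $d+1$ of them [LS].

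**Lemma 2.1.** *Suppose the $s$-components of $Z$ have diameter at most $D$, and the $s'$-components of $Z'$ have diameter at most $D'$, where $s'\ge D+2s$. Then the $s$-components of $Z\cup Z'$ have diameter at most $D'+2s'$.*

*Proof.* An $s$-path in $Z\cup Z'$ that misses $Z'$ has diameter at most $D$. Otherwise, its visits to $Z'$ form an $s'$-path, and each of its points is within $s'$ of such a visit. ∎

**Lemma 2.2.** *Suppose a function $b$ on a metric space $Z$ takes at most two values on each set of diameter at most $3s$. Then $Z=Z_0\sqcup Z_1$, where each $s$-component of each $Z_i$ lies in the $s$-neighbourhood of a fibre of $b$.*

*Proof.* Let $Z_0$ consist of the points $z$ for which $b$ is constant on $B(z,s)$. Then $b$ is constant along $s$-paths in $Z_0$. For $z\in Z_1$, the set $b(B(z,s))$ has two elements. This pair is constant along $s$-paths in $Z_1$, since the union of two consecutive balls has diameter at most $3s$. ∎

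All continuous paths below are rectifiable. We use freely that a path with distinct endpoints contains an arc with the same endpoints.

## 3. Forks and their local properties

### 3.1. Cacti

Let $C$ be a simple closed curve in a cactus. All paths from a point $z$ to $C$ first meet $C$ at the same point. Otherwise two such paths would contain an arc meeting $C$ exactly in its two distinct endpoints, which gives a theta. We call this point the *gate* $\pi_C(z)$. Points joined by a path missing $C$ have the same gate.

**Lemma 3.1.** *In a cactus, let $Q$ be a connected finite union of geodesic segments. Let $\alpha_1,\alpha_2$ be arcs with endpoints in $Q$. If points $m_i\in\alpha_i\setminus Q$ are joined by a path missing $Q$, then $m_2\in\alpha_1$.*

*Proof.* Let $\alpha$ be the component of $\alpha_1\setminus Q$ containing $m_1$. Join its endpoints by an arc in $Q$ to obtain a simple closed curve $C$. The given path shows that $\pi_C(m_2)\in C\setminus Q=\alpha$.

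Each of the two halves of $\alpha_2$ starting at $m_2$ can be continued inside $Q$ to $C$. So both halves contain $\pi_C(m_2)$. Their only common point is $m_2$, and hence $m_2=\pi_C(m_2)\in\alpha_1$. ∎

### 3.2. Forks

Let $X$ be a geodesic space. For a base point $o$, put $f=f_o=d(o,\cdot)$ and $S(t)=f^{-1}(t)$. A *descent* from $x$ is a geodesic from $x$ to $o$. Throughout,
$$\lambda=10^5,\qquad L\ge10^6.$$

A point $x$ is a *$\rho$-fork* if there are points $y,y'$, its *tips*, with
$$d(x,y)=d(x,y')=L\rho,\qquad d(y,y')\ge(2L-1)\rho,$$
$$f(y),f(y')\le f(x)-(L-1)\rho .$$
Write $F_L(o,\rho)$, or simply $F(o,\rho)$, for the set of $\rho$-forks. Clearly
$$x\in F_L(o,\rho)\ \Longrightarrow\ d(o,x)\ge(L-1)\rho. \tag{1}$$
Moving the tips towards $x$ along geodesics shows that
$$F_L(o,\rho)\subset F_{L'}(o,\rho')\quad\text{if }\rho\le\rho'\text{ and }L'\rho'\le L\rho. \tag{2}$$

**Lemma 3.2.** *Let $x\notin F(o,\rho)$ and $f(x)\ge\rho$. For a path $\gamma$ from $x$ to $o$ of length at most $f(x)+\rho$, define $y(\gamma)$ as follows. If $f(x)\le L\rho$, it is the terminal point $o$. Otherwise it is the first point of $\gamma$ at distance $L\rho$ from $x$.*

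*The part of $\gamma$ up to $y(\gamma)$ has length at most $(L+1)\rho$. For any two such paths, every geodesic $[y(\gamma),y(\gamma')]$ misses $B(x,\rho/2)$.*

*Proof.* The first case is clear. In the second, $f(y(\gamma))\ge f(x)-L\rho$ gives the length bound. Also $f(y(\gamma))\le f(x)+\rho-L\rho$. Since $x$ is not a fork, $d(y(\gamma),y(\gamma'))<(2L-1)\rho$. A path between these points that meets $B(x,\rho/2)$ has length at least $(2L-1)\rho$. ∎

### 3.3. Three properties

Fix $o$, $\rho>0$ and $t\ge\rho$, and put $\sigma=\rho/(300\lambda)$.

For $x\in S(t)\setminus F(o,\rho)$, let $T(x)$ be the set of points of $S(t-\rho/10)$ that lie on descents from points of $S(t)\cap B(x,\rho/100)$. An ordered pair $(z,z')$ is a *split pair* if $d(z,z')\ge\sigma$ and $z,z'\in T(x)$ for some such $x$.

We say that $X$ is *$L$-good at scale $\rho$* if the following hold for all $o$ and all $t\ge\rho$.

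* **(G1)** If $x_1,x_2\in F(o,\rho)$ and $10\rho\le d(x_1,x_2)\le10^3\rho$, then $x_1\in F(o,\lambda\rho)$.
* **(G2)** Among any three points of a set $T(x)$, two are at distance less than $\sigma/100$.
* **(G3)** If $(z,z')$ and $(w,w')$ are split pairs with $d(z,w),d(z',w')\le\sigma/3$, then both distances are less than $\sigma/100$.

**Proposition 3.3.** *Fix $L\ge10^6$.*

1. *In a cactus sequence, all but finitely many spaces are $L$-good at every scale.*
2. *A Cayley graph all of whose asymptotic cones are cacti is $L$-good at every sufficiently large scale.*

*Proof.* Otherwise one of the three properties has a sequence of counterexamples. Rescale them so that $\rho=1$, and take an ultralimit based at the offending configuration. In both cases the limit $Y$ is a cactus.

Each argument below uses a bounded number of geodesics of bounded rescaled length, and these converge to geodesics of $Y$. After subtracting constants, the functions $f$ converge to a $1$-Lipschitz function that decreases at unit speed along limits of descents. We keep the same notation in the limit.

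**(G1).** Suppose $x_1\notin F(o,\lambda)$. Let $y_i,y_i'$ be tips for $x_i$. For each tip $y$ of $x_i$, follow geodesics from $x_1$ to $x_i$, then to $y$, then to $o$. These four paths have length at most $f(x_1)+2001$. The descent from each tip stays at distance at least $L-1001>\lambda/2$ from $x_1$.

By (1), Lemma 3.2 applies at $x_1$ at scale $\lambda$. The points it provides lie on these four descents. In $Y$ we therefore obtain a connected finite union $Q$ of geodesics that contains all four tips and misses the open ball of radius $\lambda/2$ about $x_1$.

Let $m_i$ be the last common point of $[x_i,y_i]$ and $[x_i,y_i']$. Since $d(y_i,y_i')\ge2L-1$, we have $d(x_i,m_i)\le1/2$. The parts of these two geodesics beyond $m_i$ form an arc $\alpha_i$ from $y_i$ to $y_i'$. By the definition of a fork,
$$f(z)\le f(x_i)+1-d(x_i,z)\qquad(z\in\alpha_i). \tag{3}$$

The broken geodesic $m_1,x_1,x_2,m_2$ misses $Q$. Lemma 3.1 gives $m_2\in\alpha_1$ and $m_1\in\alpha_2$. Now (3) yields
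$$f(x_2)\le f(x_1)+2-d(x_1,x_2),$$
and the same inequality with the indices exchanged. Adding them gives $d(x_1,x_2)\le2$, a contradiction.

**A construction for (G2) and (G3).** Normalize the height so that $h=0$ on $S(t-1/10)$. Suppose that $z_i\in T(x)$ lies on a descent from $x_i\in S(t)\cap B(x,1/100)$. Apply Lemma 3.2 to the paths consisting of $[x,x_i]$ followed by these descents. It gives points $y_i$ further down the descents, and geodesics $[y_i,y_j]$ missing $B(x,1/2)$.

Pass to $Y$, and let $V$ be the open ball of radius $1/2$ about $x$. Partition $Y$ into
$$H^+=V\cap\{h>0\},\qquad H^0=V\cap\{h=0\},\qquad H^-=Y\setminus(H^+\cup H^0).$$
Apart from their endpoints, the *upper path* $z_1,x_1,x,x_2,z_2$ lies in $H^+$, and the *lower path* $z_1,y_1,y_2,z_2$ lies in $H^-$. If $z_1\ne z_2$, arcs inside these two paths form a simple closed curve $C$ with
$$C\cap H^0=\{z_1,z_2\}. \tag{4}$$

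**(G2).** A failure gives three distinct points $z_1,z_2,z_3\in H^0$. By (4), $z_3\notin C$. Travel from $z_3$ through $x_3$ to $x$, and then along the upper path to a point of $C\cap H^+$. This shows that $\pi_C(z_3)\in H^+$. Travelling instead through $y_3$ to $y_1$, and then along the lower path, shows that $\pi_C(z_3)\in H^-$. This is a contradiction.

**(G3).** The construction gives simple closed curves $C$ through $z,z'$ and $\widetilde C$ through $w,w'$. The gates $\pi_C(w)$ and $\pi_C(w')$ lie on $[w,z]$ and $[w',z']$ respectively. They are distinct because $d(z,z')\ge\sigma$.

Hence both arcs of $\widetilde C$ from $w$ to $w'$ meet $C$, so both contain $\pi_C(w)$. Thus $\pi_C(w)\in\{w,w'\}$. Since $d(w,\pi_C(w))\le\sigma/3<d(w,w')$, we conclude that $w\in C$.

The point $w$ also lies in the set $H^0$ associated with $C$. By (4) it equals $z$ or $z'$, and hence equals $z$. Similarly $w'=z'$. This contradicts the failure of (G3). ∎

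## 4. Proofs of Theorems B and C

In Sections 4.1–4.4, $X$ is a complete geodesic space that is $L$-good at every scale. None of the constants obtained depends on $L$. Given $\rho_0>0$, we write $\rho_j=\lambda^j\rho_0$ for $j\in\mathbb Z$.

### 4.1. Chains of forks

Let $O$ be a set of one or two base points, and put $F_j=\bigcup_{o\in O}F(o,\rho_j)$. An *$O$-chain* is a finite sequence in which each two consecutive points lie in a specified ball $B(c,30\rho_i)$ with $c\in F_i$. The integer $i$ is the *level* of that step.

**Lemma 4.1.** *If an $O$-chain with all levels at most $j$ starts at $z_0$ and leaves $B(z_0,500\rho_j)$, then $F_{j+1}$ meets $B(z_0,500\rho_j)$.*

*Proof.* Fix a lower bound $i_0$ for the levels and induct on $j$. For $j=i_0-1$ there are no steps, so there is nothing to prove.

We first show that every point $z$ of the chain is within $31\rho_j$ of a point of $F_j$. Follow the chain from $z$, in a suitable direction, until it first leaves $B(z,500\rho_{j-1})$. If this part has a step of level $j$, the centre of that step is within $500\rho_{j-1}+30\rho_j\le31\rho_j$ of $z$. Otherwise the inductive hypothesis applies to this part.

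All steps have length at most $60\rho_j$. So there are chain points $z_1,z_2$ whose distances from $z_0$ lie in $[80\rho_j,140\rho_j]$ and $[220\rho_j,280\rho_j]$ respectively. Choose points of $F_j$ within $31\rho_j$ of $z_0,z_1,z_2$. Their pairwise distances lie in $[18\rho_j,482\rho_j]$. Two of them are forks for the same base point, and (G1) completes the proof. ∎

### 4.2. Spheres

Fix a base point $o$.

**Lemma 4.2.** *For $t\ge\rho$ there is a map $\varphi:S(t)\to S(t-\rho/10)$ that moves points by at most $\rho/9$ and has the following property. If $E\subset S(t)\setminus F(o,\rho)$ has diameter at most $\rho/100$, then*
$$|\varphi(E)|\le2\qquad\text{or}\qquad\operatorname{diam}\varphi(E)\le\rho/(100\lambda).$$

*Proof.* Call two split pairs equivalent if their corresponding coordinates are within $\sigma/3$. By (G3), this is an equivalence relation, and equivalent pairs are coordinatewise within $\sigma/100$. Choose a representative of each class.

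For each $x\in S(t)$ choose a descent, and let $p(x)$ be its point on $S(t-\rho/10)$. Suppose that $x$ is not a fork and that some $z'\in T(x)$ satisfies $d(p(x),z')\ge\sigma$. Choose such a $z'$, and let $\varphi(x)$ be the first coordinate of the representative of $(p(x),z')$. In all other cases put $\varphi(x)=p(x)$. Always $d(\varphi(x),p(x))\le\sigma/100$, which gives the displacement bound.

If $\operatorname{diam}p(E)\le2\sigma$, then $\operatorname{diam}\varphi(E)\le3\sigma=\rho/(100\lambda)$.

Otherwise fix $a,b\in p(E)$ with $d(a,b)>2\sigma$. For every $x\in E$ we have $a,b\in T(x)$, so a split pair was chosen for $x$. By (G2), each point of $T(x)$ is within $\sigma/100$ of $a$ or $b$. The chosen pair is therefore coordinatewise within $\sigma/100$ of $(a,b)$ or of $(b,a)$. At most two equivalence classes occur, so $|\varphi(E)|\le2$. ∎

**Lemma 4.3.** *For $t\ge2\rho_0$ there is a partition of $S(t)$ such that:*

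1. *each set of diameter at most $\rho_0/100$ meets at most two parts;*
2. *if $d(x,F(o,\rho_1))>501\rho_0$, the part containing $x$ lies in $B(x,501\rho_0)$.*

*Proof.* Put $t_0=t$ and $t_{j-1}=t_j-\rho_j/10$ for $j\le0$. Then $t_j\ge\rho_0$ for all these $j$. Lemma 4.2, at scale $\rho_j$, gives maps $\varphi_j:S(t_j)\to S(t_{j-1})$.

Apply $\varphi_0,\varphi_{-1},\dots$ successively to $x\in S(t)$. By completeness the images converge to a point $\Phi(x)$. This point is within $\rho_j/8$ of the image of $x$ on $S(t_j)$. Put $x$ and $x'$ in the same part if $\Phi(x)$ and $\Phi(x')$ are equal or are joined by an $\{o\}$-chain with levels at most $0$.

To prove (1), let $\operatorname{diam}E\le\rho_0/100$, and let $E_j$ be the image of $E$ on $S(t_j)$. By Lemma 4.2, one of the following occurs.

* Some $E_j$ has at most two points. Then $|\Phi(E)|\le2$.
* Some $E_j$ has diameter at most $\rho_j/100$ and contains a $\rho_j$-fork $c$. Then $\Phi(E)\subset B(c,\rho_j)$, so $E$ lies in one part.
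* We have $\operatorname{diam}E_j\le\rho_j/100$ for every $j\le0$. Then $\Phi$ is constant on $E$.

For (2), the ball $B(\Phi(x),500\rho_0)$ misses $F(o,\rho_1)$. By Lemma 4.1, every chain from $\Phi(x)$ with levels at most $0$ stays in this ball. Since $\Phi$ moves points by at most $\rho_0/8$, the claim follows. ∎

### 4.3. Colouring away from forks

**Lemma 4.4.** *Suppose $Z\subset\{t\le f\le t+3s\}$, where $t\ge0$, and $d(Z,F(o,10^8s))\ge10^6s$. Then $Z$ has a partition into sets of diameter at most $6\cdot10^5s$ such that each set of diameter at most $3s$ meets at most two parts. Consequently $Z$ has a $(2,s,10^6s)$-colouring.*

*Proof.* Put $\rho_0=10^3s$, so that $\rho_1=10^8s$. If $t<2\rho_0$, use a single part.

Otherwise project $Z$ to $S(t)$ along descents and pull back the partition of Lemma 4.3. Points move by at most $3s$. A set of diameter at most $3s$ therefore projects to a set of diameter at most $9s\le\rho_0/100$. By Lemma 4.3(2), the parts of $Z$ have diameter at most $501\rho_0+6s$. The last assertion follows from Lemma 2.2. ∎

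**Lemma 4.5.** *Suppose $d(Z,F(o,\rho))\ge10^{13}s$ for all $\rho\in[s,10^{15}s]$. Then $Z$ has a $(3,s,10^{13}s)$-colouring.*

*Proof.* Divide $Z$ into layers $Z_i=Z\cap\{is\le f<(i+1)s\}$. An $s$-path cannot skip a layer.

By Lemma 4.4, each *slab* $Z_{4i+1}\cup Z_{4i+2}\cup Z_{4i+3}$ has a $(2,s,10^6s)$-colouring, with colours $a,b$. Recolour it as follows.

| Layer | $a$ becomes | $b$ becomes |
|---|---|---|
| $Z_{4i+1}$ | 1 | 2 |
| $Z_{4i+2}$ | 3 | 2 |
| $Z_{4i+3}$ | 3 | 1 |

A monochromatic $s$-path in a slab was already monochromatic before recolouring. So the monochromatic $s$-components of the union of all slabs have diameter at most $10^6s$. Moreover, no monochromatic $s$-path crosses a slab, since each colour is absent from one of its layers.

Put $s'=2\cdot10^6s$. By Lemma 4.4, each remaining layer $Z_{4i}$ has a $(2,s',10^6s')$-colouring, for which we use colours 1 and 2. A monochromatic $s$-path in $Z$ meets at most one of these layers. By Lemma 2.1, its diameter is at most $10^6s'+2s'\le10^{13}s$. ∎

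### 4.4. Changing the base point

**Lemma 4.6.** *For every $\rho_0>0$ there is a map $b:X\to X$ such that:*

1. *$B(x,\rho_0)$ misses $F(b(x),\rho_0)$ for every $x$;*
2. *$b$ takes at most two values on each set of diameter at most $\rho_0$.*

*Proof.* **Step 1: regions around isolated forks.** For $o\in X$ and $j\ge0$, call $c\in F(o,\rho_j)$ *isolated* if
$$F(o,\rho_j)\cap B(c,10^3\rho_j)\subset B(c,10\rho_j).$$
By (G1), every point of $F(o,\rho_j)\setminus F(o,\rho_{j+1})$ is isolated.

Choose a maximal set $N(o,j)$ of isolated forks with pairwise distances greater than $10\rho_j$. These distances then exceed $10^3\rho_j$. Every isolated fork is within $10\rho_j$ of a point of $N(o,j)$.

For $c\in N(o,j)$, let $U(o,j,c)$ consist of $B(c,20\rho_j)$ and all points joined to it by $\{o,c\}$-chains with levels in $[0,j-1]$. We claim that
$$U(o,j,c)\subset B(c,21\rho_j). \tag{5}$$

Suppose such a chain ends outside $B(c,21\rho_j)$. Its last point $z$ in $B(c,20\rho_j)$ satisfies $d(z,c)\ge19\rho_j$. Apply Lemma 4.1, with $j-1$ in place of $j$, to the rest of the chain. It gives a point of $F(o,\rho_j)\cup F(c,\rho_j)$ whose distance from $c$ lies in $[18\rho_j,21\rho_j]$. This point cannot lie in $F(o,\rho_j)$, because $c$ is isolated. It cannot lie in $F(c,\rho_j)$, by formula (1). This proves (5).

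For fixed $o$ and $j$, the sets $U(o,j,c)$ are therefore more than $900\rho_j$ apart.

**Step 2: definition of $b$.** Fix $o_*\in X$. For each $x$, define $b_j(x)$ by downward induction. Start with $b_j(x)=o_*$ for all large $j$. Given $o=b_{j+1}(x)$, put
$$b_j(x)=\begin{cases}c&\text{if }x\in U(o,j,c)\text{ for some }c\in N(o,j),\\ o&\text{otherwise.}\end{cases}$$
In the first case we say that $x$ is *reassigned* at stage $j$. By formulas (1) and (5), there is no reassignment from $o_*$ when $\rho_j>d(x,o_*)$. So the definition does not depend on where the induction starts. Put $b=b_0$.

**Step 3: avoiding forks.** We show that $B(x,\rho_j)$ misses $F(b_j(x),\rho_j)$ for all $j\ge0$. For large $j$ this follows from formula (1). Assume it for $j+1$, and put $o=b_{j+1}(x)$.

If $x$ is reassigned to $c$, then $d(x,c)\le21\rho_j$, and formula (1) applies again. Suppose $x$ is not reassigned, and let $y\in F(o,\rho_j)\cap B(x,\rho_j)$. By induction $y\notin F(o,\rho_{j+1})$, so $y$ is isolated. Then $x$ is within $11\rho_j$ of a point of $N(o,j)$ and would have been reassigned. This contradiction proves assertion 1.

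**Step 4: at most two values.** Let $\operatorname{diam}E\le\rho_0$, and suppose $b$ is not constant on $E$. Let $j$ be largest such that $b_j$ is not constant on $E$, and write $b_{j+1}(E)=\{o\}$. Then $E$ meets exactly one set $U=U(o,j,c)$, and $E\not\subset U$. In particular, $b_j(E)=\{o,c\}$.

Suppose some $x\in E$ is reassigned at a stage $i<j$, and take the largest such $i$. Then $x\in U(o',i,c')$ for some $o'\in\{o,c\}$ and $c'\in F(o',\rho_i)$. By (5), $E\subset B(c',22\rho_i)$. Any two points of $E$ thus form a step of level $i$ in an $\{o,c\}$-chain. Since $E$ meets $U$, this forces $E\subset U$, a contradiction. Hence $b(E)=\{o,c\}$. ∎

### 4.5. Proof of Theorem B

Put $L_1=10^6$ and $L_2=10^{36}$. By Proposition 3.3, for large $k$ the space $X=X_k$ is both $L_1$-good and $L_2$-good at every scale.

Given $s>0$, put $s'=10^{14}s$ and $R=10^{30}s$. For $o\in X$ let
$$Z_o=\{x:d(x,F_{L_1}(o,R))\ge R/2\}.$$
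By (2), $F_{L_2}(o,\rho)\subset F_{L_1}(o,R)$ for all $\rho\in[s,R]$. Lemma 4.5, with $L=L_2$, therefore gives each $Z_o$ both a $(3,s,10^{13}s)$-colouring and a $(3,s',10^{13}s')$-colouring.

Take $b$ from Lemma 4.6, with $L=L_1$ and $\rho_0=R$. Apply Lemma 2.2 at scale $s'$ to write $X=X^0\sqcup X^1$. Each $s'$-component of each $X^i$ lies in the $s'$-neighbourhood of some $b^{-1}(o)$, and hence in $Z_o$.

Colour these components separately. This gives a $(3,s,10^{13}s)$-colouring of $X^0$ and a $(3,s',10^{13}s')$-colouring of $X^1$. By Lemma 2.1, together they form a $(3,s,10^{28}s)$-colouring of $X$. ∎

### 4.6. Proof of Theorem C

Let $X$ be the Cayley graph. By Proposition 3.3, it is $L_1$-good and $L_2$-good at all scales $\rho\ge\rho_*$, for some $\rho_*\ge10$. Let $M\ge2$ bound the number of vertices in any ball of radius $\rho_*$.

For $\rho_0\ge\rho_*$, the proof of Lemma 4.6 is unchanged, since it uses only scales at least $\rho_0$.

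In Lemma 4.3, stop at the first sphere $S(t_j)$ with $\rho_j<\rho_*$. Let $\Phi(x)$ be a vertex nearest to the image of $x$ on that sphere, chosen as a function of this image. Use only chain steps of levels $i\le0$ with $\rho_i\ge\rho_*$. In the third case of that proof we now have $|\Phi(E)|\le M$. The other two cases are unchanged. So is the diameter estimate, as $\Phi$ moves points by at most $\rho_0/4$. Thus Lemma 4.3, and the partition statement of Lemma 4.4 for $s\ge\rho_*$, hold with $M$ in place of two.

For $s\ge\rho_*$, take $b$ and $Z_o$ as in Section 4.5. Label $x$ by three data:

* the point $o=b(x)$;
* the integer $i=\lfloor f_o(x)/s\rfloor$;
* its part in the partition of $Z_o\cap\{is\le f_o<(i+1)s\}$ given by Lemma 4.4.

Points with the same label are within $10^6s$ of each other. A set of diameter at most $s$ carries at most $4M$ labels. For $s<\rho_*$, partition the group into singletons. The group therefore has Assouad–Nagata dimension at most $4M-1$. ∎

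## 5. Burnside groups form cactus sequences

### 5.1. Results used from Olshanskii's theory

For large odd $n$, the group $G=\mathbf B(m,n)$ has the graded presentation of [Ol, §§18–19]. Its relators are words $A^n$, where $A$ runs through a set of *periods*. The rank of $A^n$, and of a diagram cell with that label, is $|A|$. An equality holds *in rank $i$* if it follows from the relators of rank at most $i$. Each period $A$ is *simple in rank $|A|-1$* in the sense of [Ol, §18].

In the Cayley graph, the closed path from $g$ labelled $A^n$ is a *relator cycle*. We disregard its starting point, and index these cycles by the pairs $(A,g\langle A\rangle)$.

The small parameters of [Ol, §15.1] are chosen successively, each sufficiently small in terms of the earlier ones, with $1/n$ last. The presentation does not depend on the auxiliary parameters. Thus, **for each $0<\eta\le1/100$, statements (O1)–(O3) hold for all sufficiently large odd $n$, uniformly in $m$**. The cited results on A-maps apply to reduced diagrams by [Ol, Lemma 19.4]. They are also restated in [GGO, §§3–4].

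**(O1)** [Ol, Theorem 13.1, Corollary 17.1]. A word $W$ that is trivial in $G$ bounds a reduced disc diagram. Each cell $\Pi$ of this diagram satisfies $(1-\eta)|\partial\Pi|<|W|$.

In particular, the Cayley graph has girth at least $n/2$. Also, a trivial word of length at most $\frac34n|A|$ is trivial in rank $|A|-1$.

**(O2)** [Ol, Corollary 16.1, Lemmas 15.3 and 15.4]. Divide the boundary of a reduced disc diagram of positive rank into three sections. There are a cell $\Pi$ and disjoint contiguity subdiagrams of $\Pi$ to the sections, at most one for each section, with the following properties. Their boundaries are $p_iu_ip_i'q_i$, where $u_i$ lies on $\partial\Pi$ and $q_i$ lies on the corresponding section, and
$$\sum_i|u_i|>(1-\eta)|\partial\Pi|,\qquad |p_i|,|p_i'|\le\eta|\partial\Pi|,\qquad |q_i|\ge|u_i|-2\eta|\partial\Pi|.$$

**(O3)** [Ol, Lemma 19.5, Theorem 17.1]. If a subword $V$ of a power of a period $A$ equals $W$ in rank $|A|-1$, then $|W|\ge(1-\eta)|V|$.

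We also use the following consequence of [Ol, Lemma 18.7], obtained by fixing one admissible choice of the auxiliary parameters.

**(O4)** There are constants $\gamma_0>0$ and $M_0$, independent of $m$ and of the large odd exponent $n$, with the following property. Let $A$ be a period and $M\ge M_0$. If $W_1A^MW_2=A^M$ in rank $|A|-1$ and $|W_1|+|W_2|\le\gamma_0M|A|$, then $W_1$ equals a power of $A$ in that rank.

### 5.2. Two consequences

**Lemma 5.1.** *If $q$ is a subpath of a relator cycle $C$ and $|q|\le|C|/2$, then the endpoints of $q$ are at distance at least $|q|/2$.*

*Proof.* Otherwise $q$ and a geodesic form a loop of length at most $\frac34|C|$. By (O1), its label is trivial in rank $|A|-1$, where $A$ is the period of $C$. This contradicts (O3). ∎

Call a closed edge path *$K$-taut* if any two of its vertices $u,v$ divide it into two subpaths, one of which has length at most $Kd(u,v)$. Here vertices are counted as positions along the path.

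**Lemma 5.2.** *Let $K\ge1$ and $K\eta<1/6$. Let $c$ be a $K$-taut closed path with three distinct marked vertices. There is a relator cycle of length at most $2|c|$ that passes within $8K\eta|c|$ of each marked vertex.*

*Proof.* The path $c$ is simple, so a reduced diagram for it has positive rank. Apply (O2), dividing the boundary at the marked vertices, and put $\ell=|\partial\Pi|$. Then
$$|c|\ge\sum|q_i|\ge(1-7\eta)\ell\ge\ell/2.$$

Call the subpaths of $c$ between consecutive arcs $q_i$ *gaps*, allowing gaps of length zero. Every marked vertex lies in a gap. By planarity, the endpoints of a gap are joined by two side arcs $p_i$ or $p_i'$ and an arc of $\partial\Pi$ between consecutive $u_i$. They are therefore at distance at most $3\eta\ell$.

By tautness, either the gap or its complement has length at most $3K\eta\ell<\ell/2$. The complement contains all the $q_i$, so it is the gap that is short. Each marked vertex is thus within $(3K+1)\eta\ell\le8K\eta|c|$ of the image of $\partial\Pi$. ∎

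### 5.3. The limit

**Proposition 5.3.** *Let $m_k\ge2$, and let $n_k\to\infty$ be odd. The standard Cayley graphs $X_k$ of $\mathbf B(m_k,n_k)$ form a cactus sequence.*

*Proof.* Let $Y=\lim_\omega(X_k,d/s_k,x_k)$. All limits and asymptotic estimates below are taken along $\omega$. If $s_k$ is bounded along $\omega$, then $Y$ is an $\mathbb R$-tree by the girth bound. So assume $s_k\to\infty$.

A *limit circle* is the limit of relator cycles $C_k$ at distance $O(s_k)$ from $x_k$, where $0<\lim|C_k|/s_k<\infty$. By Lemma 5.1 it is a simple closed curve. The period of $C_k$ has length $|C_k|/n_k=o(s_k)$.

**Step 1. Any three distinct points on a rectifiable simple closed curve in $Y$ lie on a limit circle.**

Parametrize the curve by an injective $\Lambda$-Lipschitz map $\Gamma:\mathbb R/\mathbb Z\to Y$. Choose sequences of vertices representing its values at dyadic parameters. Join the vertices for consecutive multiples of $2^{-N_k}$ by geodesics, where $N_k\to\infty$ sufficiently slowly. This gives closed edge paths
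$$c_k:\mathbb R/\mathbb Z\to X_k$$
that are $2\Lambda s_k$-Lipschitz and converge pointwise to $\Gamma$.

Choose $\eta_k\to0$ such that (O2) holds in $X_k$ with $\eta=\eta_k$. Then choose $K_k\to\infty$ with $K_k\eta_k\to0$.

Modify $c_k$ repeatedly as follows. Suppose a parameter interval $I$ of length at most $1/2$ has endpoints mapped to vertices $u,v$, and the path over $I$ has length greater than $K_kd(u,v)$. Replace that path by a geodesic parametrized on $I$, and mark $I$. The length is an integer and decreases, so this process ends with a $K_k$-taut path $c_k'$.

Each replacement saves at least $K_k-1$ times the length it inserts. The total inserted length is therefore at most
$$e_k=2\Lambda s_k/(K_k-1)=o(s_k).$$
Let $\delta_k$ be the supremum of the circle distances between parameters $t,t'$ with $d(c_k(t),c_k(t'))\le e_k$. The uniform Lipschitz bound and the injectivity of $\Gamma$ imply that $\delta_k\to0$.

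We claim that, at every stage, each component of the union of the marked intervals has length at most $\delta_k$. Inductively, the component $J$ containing a newly marked interval has length at most $1/2+2\delta_k<1-\delta_k$. Its endpoints retain their original images, and the current path over $J$ has length at most $e_k$. So the circle distance between its endpoints is at most $\delta_k$. This forces $|J|\le\delta_k$ and proves the claim.

It follows that $d(c_k'(t),c_k(t))\le e_k+2\Lambda s_k\delta_k=o(s_k)$ for all $t$. Hence $c_k'$ also converges to $\Gamma$. Apply Lemma 5.2 to vertices of $c_k'$ representing the three given points. The resulting relator cycles have length $O(s_k)$ and pass within $o(s_k)$ of these vertices. Their limit contains three distinct points, so it is a limit circle.

**Step 2. Suppose that limit circles $C,C'$ both contain points $u,v$ with**
$$0<d(u,v)\le\tfrac1{10}\min(\operatorname{diam}C,\operatorname{diam}C').$$
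**Then $C=C'$.**

Let $A,A'$ be the periods of the approximating cycles $C_k,C_k'$; we suppress the index $k$ on words and group elements. After exchanging $u$ and $v$ if necessary, represent them by vertices $g$ and $gA^M$ of $C_k$, where $C_k$ is indexed by $(A,g\langle A\rangle)$ and $0\le M\le n_k/2$.

Since $u\ne v$ and $|A|=o(s_k)$, we have $M\to\infty$, and $M|A|/s_k$ is bounded away from zero. Lemma 5.1 and the bound on $d(u,v)$ give $M\le n_k/5$.

Let $a'$ be the conjugate of $A'$ that rotates $C_k'$ by one period. It moves every vertex of $C_k'$ by at most $|A'|=o(s_k)$. Since $u,v\in C'$, it also moves $g$ and $gA^M$ by $o(s_k)$. Thus the elements
$$W_1=g^{-1}a'g,\qquad W_2=(gA^M)^{-1}(a')^{-1}(gA^M)$$
are represented by words of length $o(s_k)$. They satisfy $W_1A^MW_2=A^M$.

This relation has total length less than $n_k|A|/2$. By (O1), it holds in rank $|A|-1$. Now (O4) gives $a'\in g\langle A\rangle g^{-1}$.

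Choose a vertex $w\in C_k'$ with $d(w,g)=o(s_k)$. The orbit $\langle a'\rangle w$ is $|A'|$-dense in $C_k'$. It lies within distance $d(w,g)$ of $\langle a'\rangle g\subset C_k$. Hence $C'\subset C$, and symmetry gives equality.

**Step 3. There is no theta in $Y$.**

Suppose that arcs $\alpha,\beta,\beta'$ form a theta. Choose $u,v$ in the interior of $\alpha$ with
$$0<d(u,v)\le d(u,\beta\cup\beta')/10.$$
For each $z\in\beta\cup\beta'$, the points $u,v,z$ lie on $\alpha\cup\beta$ or on $\alpha\cup\beta'$. By Step 1 they lie on a limit circle $C_z$, whose diameter is at least $10d(u,v)$. By Step 2, all the $C_z$ coincide. A single simple closed curve therefore contains both the simple closed curve $\beta\cup\beta'$ and the additional point $u$. This is impossible. ∎

**The upper bound in Theorem A.** If no suitable $n_0$ existed, there would be $m_k\ge2$ and odd $n_k\to\infty$ with $\dim_{AN}\mathbf B(m_k,n_k)>2$. This contradicts Proposition 5.3 and Theorem B. ∎

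## 6. The lower bound

Let $G=\mathbf B(m,n)$, with $m\ge2$ and $n$ large and odd. Since $\operatorname{asdim}\le\dim_{AN}$, it remains to prove that $\operatorname{asdim}G\ge2$. We use two further standard facts.

**(O5)** There are infinitely many periods. Indeed, $G$ is not finitely presented [Ad; Ol, §19].

**(O6)** The $1$-chains $[C]$ of the relator cycles form a basis of the space of finitely supported complex $1$-cycles of the Cayley graph.

Statement (O6) is the description of the relation module that follows from asphericity [Ol, §§31–32]. We recall the reason. The relator cycles span because the relators define $G$. By the Hurewicz theorem, an integral linear relation among them is represented by a spherical diagram. By asphericity, a spherical diagram of positive rank contains a cancellable pair of cells in the graded sense. These cells map to the same relator cycle with opposite orientations. The pair can be replaced by a diagram of smaller rank and its mirror image, without changing the $2$-chain. This decreases the numbers of cells, ordered lexicographically from the highest rank. By induction the $2$-chain is zero.

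**An infinite $2$-cycle.** Choose $N>mn$ periods $A_1,\dots,A_N$. Let $\mathcal C_0$ be the set of their relator cycles, and let $\ell$ bound the lengths of these cycles. The boundary map
$$\partial:\ell^2(\mathcal C_0)=\bigoplus_{i=1}^N\ell^2(G/\langle A_i\rangle)\longrightarrow\ell^2(G)^m$$
is bounded and $G$-equivariant. Its domain has von Neumann dimension $\sum_i1/|\langle A_i\rangle|\ge N/n>m$, while its target has dimension $m$. So it has a nonzero kernel [Lü, Chapter 1]. We obtain a nonzero function $c$ on $\mathcal C_0$ with
$$\sum_{C\in\mathcal C_0}c(C)[C]=0, \tag{6}$$
where the sum is finite on each edge.

**Decomposing the cycle.** Suppose $\operatorname{asdim}G\le1$. Then $G$ has a partition into sets of diameter at most some $D$ such that every ball of radius $\ell$ meets at most two parts. Assign each $C\in\mathcal C_0$ to a part that it meets.

For a part $P$, let $c_P$ be the restriction of $c$ to the cycles assigned to $P$. It has finite support. Put $z_P=\partial c_P$. By (6), $\sum_Pz_P=0$.

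At any vertex, at most two of the $z_P$ are nonzero on the incident edges. If one is nonzero there, then exactly two are, and they are negatives of each other on all those edges.

For $P\ne Q$, let $z_{PQ}$ be the restriction of $z_P$ to the edges on which $z_Q$ is nonzero. On the edges at any vertex, $z_{PQ}$ either vanishes or agrees with $z_P$. Hence it is a finitely supported cycle, and
$$z_P=\sum_{Q\ne P}z_{PQ},\qquad z_{QP}=-z_{PQ}.$$

**The contradiction.** Let $\operatorname{Fill}(z)$ be the coefficient vector of a finitely supported cycle $z$ in the basis (O6). The map $\operatorname{Fill}$ is linear and equivariant, and
$$c_P=\operatorname{Fill}(z_P)=\sum_{Q\ne P}\operatorname{Fill}(z_{PQ}).$$

The cycles supported in $B(1,D+\ell)$ form a finite-dimensional space. By equivariance, there is $R$ such that each $\operatorname{Fill}(z_{PQ})$ involves only relator cycles within distance $R$ of $P$. Also, for each $P$ only finitely many $z_{PQ}$ are nonzero. For every $C\in\mathcal C_0$, the following sum over ordered pairs is therefore finite:
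$$c(C)=\sum_{P\ne Q}\operatorname{Fill}(z_{PQ})(C).$$
It vanishes by antisymmetry. This contradicts $c\ne0$ and completes the proof of Theorem A. ∎

## References

[Ad] S. I. Adian, *The Burnside Problem and Identities in Groups*, Springer, 1979.

[BD] G. Bell and A. Dranishnikov, Asymptotic dimension, *Topology Appl.* 155 (2008).

[BDL] N. Brodskiy, J. Dydak and U. Lang, Assouad–Nagata dimension of wreath products of groups, arXiv preprint, 2006.

[BDLM] N. Brodskiy, J. Dydak, M. Levin and A. Mitra, A Hurewicz theorem for the Assouad–Nagata dimension, *J. London Math. Soc.* 77 (2008).

[BF] G. Bell and K. Fujiwara, The asymptotic dimension of a curve graph is finite, *J. London Math. Soc.* 77 (2008).

[Ca] A. Cascioli, $C^*$-selflessness for free Burnside groups, arXiv:2611.17285.

[CG] R. Coulon and D. Gruber, Small cancellation theory over Burnside groups, *Adv. Math.* 353 (2019).

[DES] M. Donoso-Echenique and E. Silva, Free Burnside groups of large odd exponent have cost 1, arXiv:2608.20472.

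[DRS] B. Durand, A. Romashchenko and A. Shen, Fixed-point tile sets and their applications, *J. Comput. System Sci.* 78 (2012).

[DS] C. Druţu and M. Sapir, Tree-graded spaces and asymptotic cones of groups, *Topology* 44 (2005).

[Ga] Ś. R. Gal, Asymptotic dimension and uniform embeddings, *Groups Geom. Dyn.* 2 (2008).

[GGO] G. Goffer, B. Greenfeld and A. Yu. Olshanskii, Asymptotic Burnside laws, arXiv:2409.09630.

[Gr] M. Gromov, *Asymptotic Invariants of Infinite Groups*, London Math. Soc. Lecture Note Ser. 182, 1993.

[HR] N. Higson and J. Roe, Amenable group actions and the Novikov conjecture, *J. Reine Angew. Math.* 519 (2000).

[LS] U. Lang and T. Schlichenmaier, Nagata dimension, quasisymmetric embeddings, and Lipschitz extensions, *Int. Math. Res. Not.* (2005).

[Lü] W. Lück, *$L^2$-Invariants: Theory and Applications to Geometry and K-Theory*, Springer, 2002.

[No] P. Nowak, On exactness and isoperimetric profiles of discrete groups, *J. Funct. Anal.* 243 (2007).

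[Ol] A. Yu. Olshanskii, *Geometry of Defining Relations in Groups*, Kluwer, 1991.

[OO] A. Yu. Olshanskii and D. Osin, $C^*$-simple groups without free subgroups, arXiv:1401.7300.

[OOS] A. Yu. Olshanskii, D. Osin and M. Sapir, Lacunary hyperbolic groups, *Geom. Topol.* 13 (2009).

[Oz] N. Ozawa, Amenable actions and exactness for discrete groups, *C. R. Acad. Sci. Paris* 330 (2000).

[Ro] J. Roe, Hyperbolic groups have finite asymptotic dimension, *Proc. Amer. Math. Soc.* 133 (2005).

[Sl] L. Sledd, Assouad–Nagata dimension of finitely generated $C'(1/6)$ groups, arXiv:1909.06646.

[Sm] J. Smith, The asymptotic dimension of the first Grigorchuk group is infinity, *Rev. Mat. Complut.* 20 (2007).

[Yu] G. Yu, The coarse Baum–Connes conjecture for spaces which admit a uniform embedding into Hilbert space, *Invent. Math.* 139 (2000).
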